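\documentclass[leqno,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setenumerate[0]{label=(\roman*)}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{proposition}[theorem]{\sc Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\sc Definition}
\newtheorem{remark}[theorem]{\sc Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
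\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fJ}{\mathfrak{J}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pole}{pole}
\DeclareMathOperator{\mult}{mult}

\title{On the linear independence of $1$-periods\\ over the values of Mahler functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that periods of $1$-motives which are linearly independent over the algebraic numbers remain so over the field generated by the values of all Mahler functions at algebraic points. In other words, W\"ustholz's analytic subgroup theorem holds for subspaces defined over that field. It follows that no non-zero elliptic period and no transcendental beta value at rational arguments is a Mahler value, and that Schneider's theorems on the functions $\wp$ and $j$ extend to Mahler values. The proof rests on a lower bound for linear forms in almost $S$-units with $1$-periods as coefficients, which we derive from an interpolation determinant.
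\end{abstract}

\medskip

\textit{MSC 2020}: 11J81 (primary); 11J87, 11J89, 11B85 (secondary).

\section{Introduction}

A basic question about two families of transcendental numbers is whether they have a member in common. We study it for the periods of $1$-motives and the values of Mahler functions. Let $\Qb\subset\C$ be the field of algebraic numbers. A \textsl{$1$-period} is a number $\ell(u)$, where $G$ is a connected commutative algebraic group over $\Qb$, the vector $u\in\Lie G(\C)$ satisfies $\exp u\in G(\Qb)$, and $\ell$ is a linear form on $\Lie G$ defined over $\Qb$. These numbers form a $\Qb$-vector space $\bP$. It contains $1$, $\pi$, the logarithms of algebraic numbers, and more generally the integrals of rational differential forms on curves over $\Qb$, along closed paths or between algebraic points \cite{HW}. After the work of Lindemann, Gelfond, Th.~Schneider \cite{Sch1,Sch2} and A.~Baker \cite{Ba}, their linear relations over $\Qb$ were determined by G.~W\"ustholz \cite{Wu}.

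\begin{theorem}[W\"ustholz, 1989]\label{thm:W}
Let $G$ be a connected commutative algebraic group over $\Qb$ and let $u\in\Lie G(\C)$ satisfy $\exp u\in G(\Qb)$. The smallest subspace of $\Lie G(\C)$ which contains $u$ and is defined over $\Qb$ is the Lie algebra of an algebraic subgroup of $G$.
\end{theorem}

A series $f\in\Qb[[z]]$ is a \textsl{Mahler function} if, for some integer $q\geq2$, the series $f(z),f(z^q),f(z^{q^2}),\dots$ are linearly dependent over $\Qb(z)$. It extends meromorphically to the open unit disc. Its values at the algebraic points of the disc other than poles are called \textsl{Mahler values}. Examples are $\sum 2^{-2^k}$, $\prod(1-2^{-2^k})$, and all real numbers whose expansion in an integer base is produced by a finite automaton. We denote by $\bM$ the field generated by all Mahler values, for all $q$ and all points. The relations among these numbers are well understood through the work of K.~Mahler \cite{Ma}, Ku.~Nishioka \cite{Ni}, P.~Philippon \cite{Ph2}, and B.~Adamczewski and C.~Faverjon \cite{AF1,AF3}.

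One expects that $\bM$ contains no transcendental period. Numbers of Liouville type can be told apart from Mahler values by the quality of their approximations \cite{AF2}. For periods this test is inconclusive. In 2026, OpenAI \cite{OA} proved that $\pi$ has irrationality exponent $2$. The method was carried over to logarithms by J.~Liu, K.~Jiang and P.~Zhang \cite{LJZ} and by G.~V.~Chudnovsky \cite{Ch}, and it has led to theorems of Ridout type for $\pi$ \cite{R1,R2}. But the Thue--Morse number also has irrationality exponent $2$ \cite{Bu}. We know of no earlier result that excludes an elliptic period from $\bM$.

We settle the question for all $1$-periods and for their quotients. Here are two applications of the main theorem. The first extends two theorems of Schneider from $\Qb$ to $\bM$.

\begin{theorem}\label{thm:Sch}
\leavevmode
\begin{enumerate}
\item Let $\wp$ be a Weierstrass function with algebraic invariants and let $\mu\in\bM$ be non-zero. Then $\mu$ is not a pole of $\wp$, and $\wp(\mu)$ is transcendental.
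\item Let $\tau\in\bM$ have positive imaginary part. Then $j(\tau)$ is transcendental unless $\tau$ is imaginary quadratic.
\end{enumerate}
\end{theorem}

Irrational automatic numbers are transcendental, by a theorem of Adamczewski and Y.~Bugeaud \cite{AB}. Hence $j(i\mu)$ is transcendental for every irrational automatic number $\mu>0$. The second application concerns classical constants.

\begin{theorem}\label{thm:quot}
A quotient of two $1$-periods which belongs to $\bM$ is algebraic. In particular, $\bM$ contains none of the following numbers:
\begin{enumerate}
\item the non-zero periods of an elliptic curve over $\Qb$, and the associated quasi-periods;
\item the beta values $B(a,b)$ with $a,b\in\Q_{>0}$ and $a,b,a+b\notin\Z$, for instance $\Gamma(1/4)^2/\sqrt\pi$;
\item the transcendental values of ${}_2F_1(a,b;c;z)$ with $a,b,c\in\Q$, $c>b>0$, $z\in\Qb$ and $|z|<1$.
\end{enumerate}
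\end{theorem}

\noindent\textbf{Main result.} Both statements come from the linear disjointness of $\bP$ and $\bM$.

\begin{theorem}\label{thm:main}
If the $1$-periods $\lambda_1,\dots,\lambda_p$ are linearly independent over $\Qb$, then they are linearly independent over $\bM$.
\end{theorem}

\begin{remark}
No restriction is placed on the Mahler equations or on the points, which may be singular. The theorem is a linear statement. It does not show that a period is transcendental over $\bM$, and it leaves open whether $\pi^2\in\bM$.
\end{remark}

Together with Theorem~\ref{thm:W}, it gives the analytic subgroup theorem over $\bM$.

\begin{theorem}\label{thm:AST}
Let $G$ and $u$ be as in Theorem~\ref{thm:W}. The smallest subspace of $\Lie G(\C)$ which contains $u$ and is defined over $\bM$ is the Lie algebra of an algebraic subgroup of $G$.
\end{theorem}

\noindent\textbf{Our strategy.} By iterating the functional equation, we write a Mahler value in terms of fixed power series at very small $S$-units. Following P.~Corvaja and U.~Zannier \cite{CZ}, we truncate these series. A relation over $\bM$ then produces many small linear forms whose variables are almost $S$-units. With algebraic coefficients, such forms would be ruled out by the subspace theorem, as in \cite{Ev}. Here the coefficients are $1$-periods. The core of the article is Theorem~\ref{thm:units}, which replaces the subspace theorem in this situation. Its constant does not depend on the number $n$ of variables, and this is essential.

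We prove it with an interpolation determinant in the sense of M.~Laurent \cite{La}. From \cite{OA} we take the use of many additive variables with separated weights, the truncation of logarithms, and the route to non-vanishing through an inequality for curves. This non-vanishing is a relative of Dyson's lemma \cite{EV}, and it relies on the argument of Faltings's product theorem \cite{Fa} and of Philippon's zero estimate \cite{Ph1}.

Three further points are needed. First, we work over the $n$-th power of an algebraic group, with one factor for each variable of the linear forms. The local estimates then become linear in the sizes of these variables, so that $S$-units cancel in the product formula. Second, for integrals of the second kind, the additive variables must be coordinates on non-trivial torsors. Third, a small linear form in periods along closed paths gives no new algebraic point. In that case we tilt the analytic leaf until it is exactly periodic, and the gain comes from periodicity, in the spirit of \cite{PW}.

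\medskip

\noindent\textbf{Outline of the article.} Section~\ref{sec:not} attaches an algebraic group to a space of $1$-periods. Section~\ref{sec:int} contains the interpolation theorem. In Section~\ref{sec:det} we state Theorem~\ref{thm:units} and construct the determinant, which is estimated in Section~\ref{sec:est}. Mahler values enter in Section~\ref{sec:mahler}. Section~\ref{sec:proof} proves a more general form of Theorem~\ref{thm:main} and deduces the other results.

\section{Notation}\label{sec:not}

\subsection{Places and heights}

Number fields are subfields of $\C$. For a place $v$ of a number field $K$, the absolute value $|\cdot|_v$ extends the usual real or $p$-adic one, and $n_v=[K_v:\Q_v]/[K:\Q]$. Thus $\sum_vn_v\log|x|_v=0$ for $x\in K^\times$. The place defined by $K\subset\C$ is called $v_0$. We write $h$ for the absolute logarithmic Weil height and $\cO_S$ for the ring of $S$-integers. For a multi-index $\bk$, the sum of its entries is $|\bk|$.

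\subsection{The group attached to a space of periods}

We identify linear forms on $\Lie G$ with invariant differential forms on $G$.

\begin{lemma}\label{lem:group}
Let $\cV\subset\bP$ be a $\Q$-vector space of finite dimension. There are a connected commutative algebraic group $G\supset\Ga$ of dimension $g+1\geq2$ and a linear form $\ell$ on $\Lie G$, all defined over $\Qb$, and a finitely generated subgroup $\Gamma\subset\Lie G(\C)$, with the following properties.
\begin{enumerate}
\item The form $\ell$ is the identity on $\Lie\Ga$.
\item It is injective on $\Gamma$, we have $\Q\,\ell(\Gamma)=\cV$, and $\exp\Gamma$ is a torsion-free subgroup of $G(\Qb)$.
\item A rational map from an irreducible complex curve to $G$ along which $\ell$ vanishes is constant.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a basis of $\cV$ and write its members as $\ell_i(u_i)$ with $u_i\in\Lie G_i(\C)$. On the Lie algebra of $G'=\Ga\times\Gm\times\prod G_i$, let $\ell$ be the sum of the first two coordinates and of the $\ell_i$. Among the connected algebraic subgroups of $G'_\C$ on which $\ell$ vanishes, there is a largest one. It is stable under $\mathrm{Aut}(\C/\Qb)$, hence defined over $\Qb$. Let $G$ be the quotient of $G'$ by this subgroup. Then $\Ga$ embeds in $G$ and $\Gm$ has non-trivial image. Let $\Gamma$ be generated by the images of the $Du_i$, where the integer $D\geq1$ kills the torsion of the subgroup of $G$ generated by the $\exp u_i$. This gives (i) and (ii).

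For (iii), the differences of points on the image curve generate a connected algebraic subgroup. It is the image of a power of the curve under an alternating sum map, and $\ell$ pulls back to zero under this map. So $\ell$ vanishes on the subgroup, which is therefore trivial.
\end{proof}

Put $B=G/\Ga$ and denote by $\bar\gamma\in B$ the image of $\gamma\in G$. The hyperplane $\fh=\ker\ell\subset\Lie G(\C)$ is identified with $\Lie B(\C)$. Each $c\in\Lie G(\C)$ decomposes as $c=c^\circ+\ell(c)$ with $c^\circ\in\fh$. We write
\[
\Gamma=\Pi\oplus\Gamma',\qquad \Pi=\Gamma\cap\ker\exp,\qquad s=\operatorname{rank}\Gamma',\qquad a=s+2g .
\]
The map $\varpi\mapsto\varpi^\circ$ embeds $\Pi$ into the period lattice of $B$, which is discrete in $\fh$. In particular $\Gamma$ has rank at most $a$.

\subsection{Charts}

We use the following classical facts \cite{Se,PW,Wu}. A connected commutative algebraic group over $\Qb$ has a locally closed projective embedding in which the exponential map is represented by an entire vector function $\Theta$ with
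$\bigl|\log\|\Theta(z)\|\bigr|=O(1+\|z\|^2)$.
For fixed algebraic points $\gamma_i$ and integers $k_i$, the height of $\sum k_i\gamma_i$ is $O(1+\max k_i^2)$.

Embed $B$ in this way. Let $A$ be a form over $\Qb$ of positive degree which vanishes on $\overline B\setminus B$ but not on all of $B$. The set $U=\{A\neq0\}\subset B$ is affine, so the $\Ga$-torsor $G\to B$ is trivial over it. Hence there is a regular function $\xi$ on the preimage of $U$ with $\xi(\gamma+x)=\xi(\gamma)+x$ for $x\in\Ga$. Replace $A$ by a power, so that $A\xi$ has no pole on $G$. The monomials of degree $\deg A$, divided by $A$, give a closed embedding $y=(y_1,\dots,y_d)$ of $U$ in $\A^d$. We call $(U,y,\xi)$ a \textsl{chart}, and we fix finitely many charts over $\Qb$ that cover $B$.

\medskip

\noindent\textbf{Growth.} For each chart there are entire functions $\Theta_0,\dots,\Theta_{d+1}$ on $\fh$ such that $y_k(\overline{\exp z})=\Theta_k/\Theta_0$ for $1\leq k\leq d$ and $\xi(\exp z)=\Theta_{d+1}/\Theta_0$, with
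\begin{equation}\label{eq:growth}
e^{-O(1+\|z\|^2)}\leq\max_{k\leq d}|\Theta_k(z)|\leq\max_{k\leq d+1}|\Theta_k(z)|\leq e^{O(1+\|z\|^2)} .
\end{equation}
Indeed $\Theta_{d+1}$ is entire, and an embedding of $G$ shows that it is a quotient of two entire functions of order at most $2$ and finite type. So it has such growth too.

\medskip

\noindent\textbf{Translations.} Fix an affine neighbourhood $U_0$ of $0$ in $B$, a section $\sigma:U_0\to G$ with $\sigma(0)=0$, and a system $t$ of $g$ local parameters at $0$, all over $\Qb$. We also write $t$ for the variable point of $U_0$. For $b=\bar\gamma$, the functions $y_k(b+t)$ and $\xi(\gamma+\sigma(t))-\xi(\gamma)$ are rational on $U\times U_0$ and regular along $U\times\{0\}$. By the Nullstellensatz they have a common denominator equal to $1$ on $U\times\{0\}$. Thus there are regular functions $P_0,\dots,P_{d+1}$ on $U\times U_0$ with
\begin{equation}\label{eq:transl}
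y_k(b+t)=\frac{P_k}{P_0}(b,t),\qquad \xi(\gamma+\sigma(t))-\xi(\gamma)=\frac{P_{d+1}}{P_0}(b,t),\qquad P_0(b,0)=1 .
\end{equation}
Each $P_k$ is a polynomial in $y(b)$ whose coefficients are regular functions on $U_0$. The expansions in $t$ of these finitely many coefficients will be called the \textsl{basic series}.

Finally, define $\zeta\in\Qb[[t]]$ by $d\zeta=-\sigma^*\ell$ and $\zeta(0)=0$. Near $t=0$ we have
\begin{equation}\label{eq:zeta}
\sigma(t)+\zeta(t)=\exp z(t),
\end{equation}
where $t\mapsto z(t)\in\fh$ is a local isomorphism. The basic series and the partial derivatives of $\zeta$ are algebraic. By Eisenstein's theorem, they converge near $0$ at every place, and their coefficients are integral at all but finitely many places.

\section{Interpolation along a foliation}\label{sec:int}

This section provides the non-vanishing of our determinant. We work over $\C$, with $G$ as in Lemma~\ref{lem:group} and with one of the charts.

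\subsection{Notation and statement}

Let $m\geq n\geq1$, and let $(x_{il})$ be an $m\times n$ matrix in which any $n$ rows are linearly independent. Put
\[
V=U^n\times\A^m,
\]
with points $(b_1,\dots,b_n,X_1,\dots,X_m)$. From now on $y_l$ stands for the block of $d$ coordinates $y(b_l)$. Around a point $(b,X)$ of $V$ we use local coordinates $(t,u)=(t_1,\dots,t_n,u_1,\dots,u_m)$, where each $t_l$ is a block of $g$ variables. They are given by
\begin{equation}\label{eq:coord}
(t,u)\longmapsto\Bigl(b_l+t_l,\ \ X_i+u_i+\sum_{l=1}^n x_{il}\Bigl(\frac{P_{d+1}}{P_0}(b_l,t_l)+\zeta(t_l)\Bigr)\Bigr).
\end{equation}
By \eqref{eq:transl} and \eqref{eq:zeta}, the inner bracket is $\xi(\gamma_l+\exp z(t_l))-\xi(\gamma_l)$ for any $\gamma_l$ above $b_l$.

Let $\partial_1,\dots,\partial_g$ be a basis of $\fh$, viewed as invariant derivations. The functions $\partial_k\xi$ and the form $\eta=d\xi-\ell$ descend to $U$. Put
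\[
\nabla_{l,k}=\partial_k^{(l)}+(\partial_k\xi)(b_l)\sum_ix_{il}\frac{\partial}{\partial X_i},\qquad
\omega_i=dX_i-\sum_lx_{il}\,\eta^{(l)},
\]
where the superscript indicates the $l$-th factor. In the coordinates \eqref{eq:coord}, the $\nabla_{l,k}$ are the partial derivatives with respect to the components of $z(t_l)$. Moreover $\partial/\partial X_i=\partial/\partial u_i$ and $\omega_i=du_i$. So the $\nabla_{l,k}$ and the $\partial/\partial X_i$ form a commuting frame on $V$.

Let $w_0',w_0,w_1,\dots,w_m$ be positive integers, let $\bw=(w_1,\dots,w_m)$, and let $\theta>0$ be rational. The monomial $t^\bk u^\nu$ and the operator $\nabla^\bk\partial_X^\nu$ are given the \textsl{weight}
\[
w_0'|\bk|+\theta^{-1}\bw\cdot\nu .
\]
The \textsl{order} of a function at a point is the least weight of a monomial in its expansion. We denote by $\cP(H)$ the space of functions on $V$ spanned by the monomials $y^\ba X^\nu$ which have degree at most $H/w_0$ in each block $y_l$ and satisfy $\bw\cdot\nu\leq H$.

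Let $\Sigma\subset G(\C)^n$ be a non-empty finite set lying above $U^n$. To $\gamma\in\Sigma$ we attach the point of $V$ with $b_l=\bar\gamma_l$ and $X_i=\sum_lx_{il}\xi(\gamma_l)$. These points are the \textsl{centres}. Note that $\gamma$ is determined by $b$ together with any $n$ of the $X_i$.

\begin{proposition}\label{prop:int}
Let $m$ be large in terms of $n$ and the charts. Suppose that
\begin{equation}\label{eq:hyp}
w_0\geq m^3w_0',\qquad \frac12\leq\theta\leq1-\frac1m,\qquad \#\Sigma\cdot\Bigl(\frac{w_0}{w_0'}\Bigr)^{gn}\theta^m\leq\frac1m .
\end{equation}
There is $\Omega\geq w_0$, depending only on the charts and on $n,m,w_0,w_0'$, with the following property. If
\begin{equation}\label{eq:sep}
w_i>\Omega\,w_1\cdots w_{i-1}\qquad(1\leq i\leq m),
\end{equation}
then for arbitrarily large multiples $H$ of $w_0$, the Taylor coefficients of weight $<H$ of an element of $\cP(H)$ can be prescribed freely at all the centres.
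\end{proposition}

We assume \eqref{eq:hyp}, \eqref{eq:sep} and $m\geq gn$ until the end of the section. The conditions on $m$ and $\Omega$ will appear in the proofs.

\subsection{Derivatives vanishing on a curve}

For a regular function $\Phi$ on $V$ and $\rho\geq0$, let $\fJ(\rho)$ be the ideal generated by the derivatives $\nabla^\bk\partial_X^\nu\Phi$ of weight at most $\rho$. The next lemma is the classical device of Baker and Coates for bounding their degrees.

\begin{lemma}\label{lem:deg}
There is $c_1\geq1$, depending only on the charts, with the following property. Let $L\leq H/(c_1w_0)$ be an integer. Suppose that $\Phi\in\cP(H)$ has degree at most $L$ in each block $y_l$ and total degree at most $L$ in $X$. Then each $\fJ(\rho)$ is generated by elements of $\cP(H)$.
\end{lemma}

\begin{proof}
Compose $\Phi$ with \eqref{eq:coord}, treating $(b,X)$ as variable. This gives a series in $\cO(V)[[t,u]]$ whose coefficients of weight at most $\rho$ generate $\fJ(\rho)$. The same is true after multiplication by the unit $\prod_lP_0(b_l,t_l)^{2L}$. For each $l$, the product is a form of degree $2L$ in the $P_k(b_l,t_l)$. So its coefficients have degree $O(L)$ in $y_l$. Their weighted degree in $X$ is still at most $H$.
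\end{proof}

\begin{lemma}\label{lem:prod}
Let $\Phi\neq0$ be as in Lemma~\ref{lem:deg}, and suppose that $\fJ(H/m)$ vanishes on an irreducible curve $C\subset V$. Then there is an index $i$ such that $\Phi$ involves $X_i$ and $\omega_i$ vanishes on $C$.
\end{lemma}

\begin{proof}
Put $\varepsilon=1/(2m^2)$ and let $Z_k$ be the zero set of $\fJ(k\varepsilon H)$ for $0\leq k\leq2m$. The least codimension of a component of $Z_k$ containing $C$ is non-decreasing in $k$, and it lies between $1$ and $2m-1$. Hence, for some $k$, the sets $Z_k$ and $Z_{k+1}$ have a common component $Z\supset C$. Let $c$ be its codimension.

Suppose that every $\partial/\partial X_i$ is tangent to $Z$. Then $Z$ contains a fibre $\{b\}\times\A^m$. All the $\nabla^\bk\partial_X^\nu\Phi$ with $|\bk|\leq\varepsilon H/w_0'$ vanish on this fibre. So the coefficients of $\Phi$, viewed as a polynomial in $X$, have multiplicity greater than $\varepsilon H/w_0'$ at $b$. By B\'ezout's theorem a non-zero coefficient has multiplicity at most $n\deg(U^n)H/w_0$. For large $m$ this contradicts $w_0\geq m^3w_0'$.

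Let $i$ be the largest index such that $\partial/\partial X_i$ is not tangent to $Z$. Then $\Phi$ involves $X_i$. Let $\lambda$ be the length of $\cO_{V,Z}/\fJ(k\varepsilon H)\cO_{V,Z}$. We claim that
\begin{equation}\label{eq:bez}
\lambda\leq c\,\deg(U^n)\,\bigl((n+1)H\bigr)^{c-1}\,\frac H{w_i}.
\end{equation}
Write $V=V'\times\A^1$, with $X_i$ as last coordinate. The projection $Z\to V'$ is generically finite onto its image. Cutting $V'$ with $\dim Z$ general hyperplanes gives a smooth variety $V''\times\A^1$ of dimension $c$, which meets $Z$ transversally at a general point. The generators from Lemma~\ref{lem:deg} have bidegree at most $((n+1)H,H/w_i)$. At that point, $c$ general linear combinations of them have an isolated zero of multiplicity at least $\lambda$. B\'ezout's inequality in a product of two projective spaces \cite[\S12.2]{Fu} now gives \eqref{eq:bez}.

Suppose that the $\nabla_{l,k}$ and the $\partial/\partial X_j$ with $j<i$ span the normal space of $Z$ at its generic point. Select a basis $D_1,\dots,D_c$ among them. Choose $f_1,\dots,f_c$ in the maximal ideal $\mathfrak p$ of $\cO_{V,Z}$ with $D_\alpha f_\beta\equiv\delta_{\alpha\beta}$ modulo $\mathfrak p$. List the operators $D^{\mathbf e}$ of weight at most $\varepsilon H$ by increasing $|\mathbf e|$. For each initial segment of the list, the elements sent into $\mathfrak p$ by all its members form an ideal. This ideal contains $\fJ(k\varepsilon H)$, because $Z\subset Z_{k+1}$. The monomials $f^{\mathbf e}$ show that these ideals decrease strictly. So $\lambda$ is at least the length of the list, whence
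\[
\lambda\geq\frac{(\varepsilon H)^c}{c!\,(w_0')^{gn}\prod_{j<i}(2w_j)} .
\]
For large $\Omega$, this is incompatible with \eqref{eq:sep} and \eqref{eq:bez}.

Therefore some non-zero conormal vector of $Z$ kills every member of the frame except $\partial/\partial X_i$. It is a multiple of $\omega_i$. Thus $\omega_i$ vanishes on the smooth part of $Z$. Its local primitives are then locally constant on $Z$, hence on $C$.
\end{proof}

\subsection{An inequality for curves}

Let $C$ be a smooth connected projective curve with a non-constant rational map to $V$. Write $\pole_P=\max\{0,-\ord_P\}$ and put
\begin{align*}
\deg C&=\sum_{P\in C}\Bigl(\frac1{w_0}\sum_l\max_k\pole_P(y_{l,k})+\max_i\frac{\pole_P(X_i)}{w_i}\Bigr),\\
\mult C&=\sum_P\min\Bigl\{\min_{l,k}\frac{\ord_P(t_{l,k})}{w_0'},\ \min_i\frac{\theta\ord_P(u_i)}{w_i}\Bigr\}.
\end{align*}
The second sum runs over the points mapped to a centre, and $(t,u)$ are the coordinates at that centre. An element of $\cP(H)$ which is non-zero on $C$ has at most $H\deg C$ poles there. If it has order at least $H'$ at every centre, then it has at least $H'\mult C$ zeros.

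\begin{lemma}\label{lem:curve}
We have $\deg C\geq(1+1/m)\mult C$.
\end{lemma}

\begin{proof}
Assume the contrary, and let $I$ be the set of indices $i$ such that $\omega_i$ vanishes on $C$.

Suppose first that $\#I<n$, and put $m'=m-\#I$. Let $H$ be large and $L=\lfloor H/(c_1w_0)\rfloor$. Consider the elements of $\cP(H)$ which have degree at most $L$ in each $y_l$ and involve no $X_i$ with $i\in I$. If $\Omega\geq2c_1w_0$, they satisfy the hypothesis of Lemma~\ref{lem:deg}. They form a space of dimension at least
\[
c_2\Bigl(\frac H{w_0}\Bigr)^{gn}\frac{H^{m'}}{m'!\prod_{i\notin I}w_i},
\]
where $c_2>0$ depends only on $n$ and the charts. To have order at least $(1+2/m)H$ at all centres imposes
\[
(1+o(1))\,\#\Sigma\cdot\frac{\bigl((1+2/m)H\bigr)^{gn+m'}\,\theta^{m'}}{(gn+m')!\,(w_0')^{gn}\prod_{i\notin I}w_i}
\]
linear conditions. By \eqref{eq:hyp}, the ratio of the second quantity to the first is at most $(1+o(1))e^42^n/(c_2m)<1$. So there is a non-zero solution $\Phi$. The generators of $\fJ(H/m)$ from Lemma~\ref{lem:deg} have order at least $(1+1/m)H$ at every centre. Comparing zeros and poles, we see that they vanish on $C$. This contradicts Lemma~\ref{lem:prod}.

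Hence $\#I\geq n$. Since any $n$ rows of $(x_{il})$ are independent, the pull-back of each $\eta^{(l)}$ to $C$ equals $df_l$ for a rational function $f_l$. Lift $b_l$ to the rational map $\gamma_l:C\dashrightarrow G$ with $\xi(\gamma_l)=f_l$. Then $\ell=d\xi-\eta$ vanishes along $\gamma_l$, so $\gamma_l$ is constant by Lemma~\ref{lem:group}. Thus $b$ and the $X_i$ with $i\in I$ are constant on $C$, and $C$ meets at most one centre. On $C$, each $u_i$ is the difference between $X_i$ and its value at that centre. Counting the zeros of a non-constant $u_i$ gives $\mult C\leq\theta\deg C$. This contradicts our assumption, as $\theta(1+1/m)<1$.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition~\ref{prop:int}}]
Let $H_0$ be a common integer multiple of $w_0'$, $w_0$, the $w_i$ and the $w_i/\theta$. Let $\overline V$ be the closure of $V$ in the projective embedding defined by $\cP(H_0)$. Let $\mathcal I$ be the ideal sheaf of finite colength which is trivial outside the centres, and which is generated in the completed local ring at each centre by the $t_{l,k}^{H_0/w_0'}$ and the $u_i^{\theta H_0/w_i}$. On the blow-up of $\mathcal I$, let $E$ be the exceptional divisor and $D$ the pull-back of the hyperplane class.

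For the normalization $C$ of a curve through a centre, we have $D\cdot C=H_0\deg C$ and $E\cdot C=H_0\mult C$. Curves missing the centres do not meet $E$, and $-E$ is positive on contracted curves. So $D-(1+1/m)E$ is nef, by Lemma~\ref{lem:curve}. Since $D-\varepsilon E$ is ample for small $\varepsilon>0$, the divisor $D-E$ is ample.

By Serre vanishing and \cite[Lemma~5.4.24]{Laz}, we get $H^1(\overline V,\mathcal I^k(k))=0$ for large $k$. Hence the sections of $\cO(k)$ surject onto $\cO/\mathcal I^k$. For large $k$ these sections lie in $\cP(kH_0)$. Elements of $\mathcal I^k$ have order at least $kH_0$ at each centre, so we may take $H=kH_0$.
\end{proof}

\section{Construction of the determinant}\label{sec:det}

This section and the next one prove the following result. The double sum in its conclusion measures how far the $x_l(N)$ are from being $S$-units.

\begin{theorem}\label{thm:units}
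Let $K$ be a number field and $\cV\subset\bP$ a $\Q$-vector space of finite dimension. There is $C_0=C_0(K,\cV)$ with the following property.

Let $S$ be a finite set of places containing the archimedean ones, and let $n\geq1$. For $N$ in an infinite set $\mathcal N$ of positive integers, let $x(N)\in\cO_S^n$ satisfy
\[
|x_l(N)|_v\leq e^{\rho_{v,l}N}\qquad(v\in S,\ 1\leq l\leq n),
\]
where the $\rho_{v,l}$ are real constants. Assume that each hyperplane of $K^n$ contains $x(N)$ for only finitely many $N$. Let $\rho_-<\rho_+$, and let $\cR\subset\cV^n$ be a $\Q$-subspace such that, for each non-zero $\lambda\in\cR$,
\begin{enumerate}[label=(\alph*)]
\item $\sum_l\lambda_lx_l(N)=O(e^{\rho_-N})$;
\item there is an index $l$ with $\lambda_l\neq0$ and $\rho_{v_0,l}\geq\rho_+$.
\end{enumerate}
Then
\[
(\rho_+-\rho_-)\dim_\Q\cR\ \leq\ C_0\sum_{l=1}^n\sum_{v\in S}n_v\rho_{v,l}.
\]
\end{theorem}

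Attach $G,\ell,\Gamma$ and the charts to $\cV$ as in Section~\ref{sec:not}. Enlarge $K$ so that the algebraic data of that section, and the points of $\exp\Gamma$, are defined over it. This extension depends only on $K$ and $\cV$. Enlarge $S$ so that the basic series and the derivatives of $\zeta$ lie in $\cO_S[[t]]$, and put $\rho_{v,l}=0$ at the new places. Neither step changes the double sum.

\medskip

\noindent\textbf{Parameters.} Let $m$ be a large integer and set
\[
Q=\lceil e^{\sqrt m}\rceil,\qquad \kappa=\log Q,\qquad w_0'=m^2,\qquad w_0=mQ^2 .
\]
Consider the $Q^s$ elements of $\Gamma'$ whose coordinates in a fixed basis lie in $\{0,\dots,Q-1\}$. For one of the charts, the set $\cC$ of those whose exponential lies above $U$ satisfies $\#\cC\gg Q^s$. We use this chart and $\Sigma=(\exp\cC)^n$. Choose $\theta\in\Q_{>0}$ with $1/(2m)\leq Q^{an}\theta^m\leq1/m$. Since $\kappa^2=O(m)$, we have
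\begin{equation}\label{eq:theta}
\theta=1-\frac{an\kappa}m+O\Bigl(\frac{\log m}m\Bigr),
\end{equation}
and \eqref{eq:hyp} holds.

Next choose $w_1,\dots,w_m\in\mathcal N$ successively, subject to \eqref{eq:sep}, so that any $n$ rows of the matrix $x_{il}=x_l(w_i)$ are independent. This is possible because each new row has to avoid only finitely many proper subspaces. Finally, let $H$ be given by Proposition~\ref{prop:int} and large in terms of all previous choices. Put
\[
T=\frac Hm,\qquad L=\frac H{w_0}=\frac T{Q^2},\qquad W=\frac{H^m}{m!\,w_1\cdots w_m}.
\]
Elements of $\cP(H)$ have total degree at most $L$ in $X$. \emph{Implied constants may depend on all the data of Theorem~\ref{thm:units}, but not on $m$, the $w_i$ or $H$.}

Fix a set of $O(L^g)$ monomials in $y$ of degree at most $L$ which restricts to a basis of the functions of degree at most $L$ on $U$. It yields a monomial basis of $\cP(H)$, through which we regard elements of $\cP(H)$ as polynomials.

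\medskip

\noindent\textbf{Substitutions.} A \textsl{tuple} in a ring is a family $A=(A_0,\dots,A_d;A^{(1)},\dots,A^{(m)})$. Given $\Phi\in\cP(H)$ and tuples $A_1,\dots,A_j$ with $0\leq j\leq n$, put
\[
\Phi[A_1,\dots,A_j]=\prod_{l\leq j}A_{l,0}^{2L}\cdot
\Phi\biggl(\Bigl(\frac{A_{l,k}}{A_{l,0}}\Bigr)_{l\leq j},\ (y_l)_{l>j},\ \Bigl(u_i+\sum_{l\leq j}x_{il}\frac{A_l^{(i)}}{A_{l,0}}\Bigr)_i\biggr).
\]
This is a polynomial in $(y_l)_{l>j}$, in $u$, and in the entries of the tuples.

Let $\zeta_i$ be the part of $\zeta$ of degree less than $w_i/m$. For $c\in\cC$ and $\gamma=\exp c$, define a tuple $A_c(t)$ in $K[[t]]$ by
\[
A_{c,k}=D_cP_k(\bar\gamma,t),\qquad
A_c^{(i)}=D_c\Bigl(P_{d+1}(\bar\gamma,t)+\bigl(\xi(\gamma)+\zeta_i(t)\bigr)P_0(\bar\gamma,t)\Bigr).
\]
The numbers $y_k(\bar\gamma)$ and $\xi(\gamma)$ have height $O(Q^2)$. So the positive integer $D_c$ can be chosen so that these entries are linear combinations of the basic series and of their products with $\zeta_i$, the coefficients being algebraic integers whose conjugates are at most $e^{O(Q^2)}$.

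For $\bc\in\cC^n$, put
\[
F_\bc(t,u)=\Phi[A_{c_1}(t_1),\dots,A_{c_n}(t_n)] .
\]
This is the expansion of $\Phi$ at the centre attached to $\bc$, with two modifications. It is multiplied by a unit of $K[[t]]$. Also, $u_i$ is shifted by a series in $t$ of order at least $w_0'w_i/m\geq w_i/\theta$. Both operations are invertible and preserve the order.

Form the matrix whose rows are the coefficients of weight $<H$ of all the $F_\bc$, and whose columns correspond to the basis of $\cP(H)$. By Proposition~\ref{prop:int}, its rows are linearly independent. Let $M$ be their number, and fix an $M\times M$ minor
\[
\Delta\in K^\times .
\]
Comparing with the volume of a simplex, we find
\begin{equation}\label{eq:M}
M\geq\#\Sigma\cdot\frac{(H/m^2)^{gn}\,(\theta H)^m}{(gn+m)!\,w_1\cdots w_m}\gg m^{-2gn-1}L^{gn}W .
\end{equation}
As $M$ grows polynomially in $H$, we may assume that $\log M\leq T$.

\section{Estimates}\label{sec:est}

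The choices made in Section~\ref{sec:det} remain in force. We bound $M^{-1}\log|\Delta|_v$ at each place, with an error $O(T\log m)$. The main terms have size $T\kappa$, which is about $T\sqrt m$.

\subsection{Places outside $S$}

\begin{lemma}\label{lem:out}
We have $\sum_{v\notin S}n_v\log|\Delta|_v\leq2TM$.
\end{lemma}

\begin{proof}
By Euler's identity, $j$ times the homogeneous part of degree $j$ of $\zeta$ has coefficients in $\cO_S$. So $\zeta_i$ becomes $S$-integral after multiplication by
$d_i=\operatorname{lcm}(1,\dots,\lfloor w_i/m\rfloor)\leq e^{2w_i/m}$.
The column of $y^\ba X^\nu$ becomes $S$-integral after multiplication by $\prod d_i^{\nu_i}\leq e^{2T}$.
\end{proof}

\subsection{Three elementary lemmas}

Fix $v\in S$. We take coefficients in $K_v$, or in $\C$ if $v=v_0$. Let $\mathcal E$ be the span of the $M$ monomials that index the columns of $\Delta$. Call $\Phi\in\mathcal E$ \textsl{normalized} if its coefficients have absolute value at most $1$. We regard the rows as linear forms on $\mathcal E$.

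\begin{lemma}\label{lem:det}
Suppose that every row is bounded by $e^{O(H)}$ on the normalized elements of $\mathcal E$, and by $e^b$ on those of a subspace of codimension $O(M/m)$, where $b=O(H)$. Then $\log|\Delta|_v\leq M(b+O(T))$.
\end{lemma}

\begin{proof}
Use a largest maximal minor to put a basis of the subspace in reduced echelon form, with entries of absolute value at most $1$. Complete it with monomials to a basis of $\mathcal E$ of determinant $\pm1$. Expanding $\Delta$ in this basis gives
$\log|\Delta|_v\leq\log M!+Mb+O(HM/m)$.
\end{proof}

For a polynomial $F=\sum F_{\ba,\nu}y^\ba u^\nu$ over a normed algebra and a real number $\rho$, put
\[
\|F\|_\rho=\sum_{\ba,\nu}\|F_{\ba,\nu}\|\,e^{\rho\,\bw\cdot\nu}.
\]
This norm is submultiplicative and non-decreasing in $\rho$.

\begin{lemma}\label{lem:subst}
\leavevmode
\begin{enumerate}
\item If the entries of $A_j$ have norm at most $e^{O(Q^2)}$, and $|x_{ij}|_v\leq e^{\rho w_i}$ for all $i$, then
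\[
\|\Phi[A_1,\dots,A_j]\|_\rho\leq e^{O(T)}\|\Phi[A_1,\dots,A_{j-1}]\|_\rho .
\]
\item Let $F$ have total degree at most $L$ in $u$. Shifting each $u_i$ by a coefficient of norm $O(Qe^{\rho w_i})$ multiplies $\|F\|_\rho$ by at most $e^{O(T)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), the substitution replaces $y_j^\ba u^\nu$, where $|\ba|,|\nu|\leq L$, by
\[
A_{j,0}^{2L-|\ba|-|\nu|}\prod_kA_{j,k}^{a_k}\prod_i\bigl(A_{j,0}u_i+x_{ij}A_j^{(i)}\bigr)^{\nu_i}.
\]
This has norm at most $e^{O(Q^2L)}e^{\rho\,\bw\cdot\nu}$, and $Q^2L=T$. In (ii), the factor is at most $O(Q)^L$.
\end{proof}

For $0\leq k\leq an$, define
\begin{equation}\label{eq:vartheta}
\vartheta(k)=\bigl(m^{-3gn-3}Q^{-k}\bigr)^{1/m}=1-\frac{k\kappa}m+O\Bigl(\frac{\log m}m\Bigr).
\end{equation}

\begin{lemma}\label{lem:count}
Let $0\leq j\leq n$ and $0\leq k\leq aj$. For each monomial $y^\ba u^\nu$ which can occur in $\Phi[A_1,\dots,A_j]$ and has $\bw\cdot\nu<\vartheta(k)H$, impose $O(Q^{k-2gj}H^{gj})$ linear conditions on $\Phi$. Then there are at most $M/m$ conditions in all.
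\end{lemma}

\begin{proof}
There are $O(L^{g(n-j)}\vartheta(k)^mW)$ such monomials, and $H=mQ^2L$. The total is therefore $O(m^{-2gn-3}L^{gn}W)$, which is $O(M/m^2)$ by \eqref{eq:M}.
\end{proof}

\subsection{Places in $S$}

Fix $\Lambda\geq1$ larger than $|\rho_-|$, $|\rho_+|$ and all the $|\rho_{v,l}|$. At the place $v$, write $\rho_l=\rho_{v,l}$ and renumber the factors so that
\begin{equation}\label{eq:order}
\Lambda=:\rho_0\geq\rho_1\geq\dots\geq\rho_n\geq\rho_{n+1}:=-\Lambda .
\end{equation}
We shall lower $\rho$ from $\Lambda$ to $-\Lambda$, making the $j$-th substitution when $\rho$ reaches $\rho_j$. By \eqref{eq:theta}, \eqref{eq:vartheta} and summation by parts,
\begin{equation}\label{eq:tel}
H\Bigl(\Lambda+\Lambda\theta-\sum_{j=0}^n(\rho_j-\rho_{j+1})\vartheta(aj)\Bigr)=a\kappa T\sum_{l=1}^n\rho_l+O(T\log m).
\end{equation}

\begin{proposition}\label{prop:S}
For every $v\in S$,
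\[
\frac1M\log|\Delta|_v\leq a\kappa T\sum_{l=1}^n\rho_{v,l}+O(T\log m).
\]
\end{proposition}

\begin{proof}
Give a power series $\sum f_\bk t^\bk$ the norm $\sum|f_\bk|_vR^{|\bk|}$. Fix $R_0\leq1$ such that $\zeta$ and the basic series have finite norm for $R=R_0$. For $R\leq R_0$, the entries of $A_c$ have norm at most $e^{O(Q^2)}$. Let $\Phi$ be normalized. Using the radius $R$, put
\[
\cM_j(R,\rho)=\max_{\bc\in\cC^j}\bigl\|\Phi[A_{c_1}(t_1),\dots,A_{c_j}(t_j)]\bigr\|_\rho .
\]
By the definition of $\cP(H)$ and Lemma~\ref{lem:subst}(i),
\begin{equation}\label{eq:chain}
\cM_0(R,\Lambda)\leq Me^{\Lambda H},\qquad
\cM_j(R,\rho_j)\leq e^{O(T)}\cM_{j-1}(R,\rho_j).
\end{equation}
A row is the coefficient of $t^\bk u^\nu$ in some $F_\bc$, with $|\bk|<H/m^2$ and $\bw\cdot\nu<\theta H$. So it is bounded by
\begin{equation}\label{eq:row}
e^{\Lambda\theta H+O(T)}\cM_n(R_0e^{-n-1},-\Lambda).
\end{equation}
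Since $\cM_j$ is non-decreasing in both arguments, every row is at most $e^{O(H)}$.

For each $0\leq j\leq n$ and each $\bc\in\cC^j$, now require that $\Phi[A_{c_1}(t_1),\dots,A_{c_j}(t_j)]$ contain no monomial $t^\bk y^\ba u^\nu$ with
\[
|\bk|<2\Lambda H\quad\text{and}\quad\bw\cdot\nu<\vartheta(aj)H .
\]
This is $O(Q^{sj}H^{gj})$ conditions for each $y^\ba u^\nu$. By Lemma~\ref{lem:count}, they define a subspace of codimension at most $(n+1)M/m$. On this subspace, each remaining monomial violates one of the two inequalities. Since $\rho_j-\rho_{j+1}\leq2\Lambda$ and $\vartheta(aj)\leq1$, we get
\[
\cM_j(R/e,\rho_{j+1})\leq e^{-(\rho_j-\rho_{j+1})\vartheta(aj)H}\cM_j(R,\rho_j).
\]
Together with \eqref{eq:chain} and \eqref{eq:row}, this bounds the logarithm of every row by the left side of \eqref{eq:tel}, up to $O(T)$. Lemma~\ref{lem:det} finishes the proof.
\end{proof}

\subsection{The place $v_0$}

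At $v_0$ we replace the formal leaves by entire ones, in order to use the small linear forms. We keep the numbering \eqref{eq:order}. We need a standard Schwarz lemma for Cartesian products, whose proof we recall.

\begin{lemma}\label{lem:schwarz}
Let $f$ be entire on $\C^q$ and let $H'\geq1$. For each variable, take at least $H'$ interpolation nodes of modulus at most $R$, counted with multiplicity. Suppose that $f$ vanishes on the product of these sets of nodes, with the corresponding mixed multiplicities. Then the supremum norms on polydiscs satisfy
$|f|_R\leq2^{q+1}3^{-H'}|f|_{7R}$.
\end{lemma}

\begin{proof}
Let $E_k$ be the remainder operator of Hermite interpolation in the $k$-th variable. By Hermite's integral formula, it has norm at most $2\cdot3^{-H'}$ from radius $7R$ to radius $R$ in that variable. The hypothesis says that $\prod_k(1-E_k)f=0$. Expand this product.
\end{proof}

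For $c\in\Gamma$, let $\Theta_c(z)$ be the tuple of entire functions on $\fh$ defined by
\[
\Theta_{c,k}(z)=\Theta_k(c^\circ+z),\qquad
\Theta_c^{(i)}(z)=\Theta_{d+1}(c^\circ+z)+\ell(c)\Theta_0(c^\circ+z).
\]
The quotients of its entries by $\Theta_{c,0}$ are the coordinates $y$ and $\xi$ of $\exp(c+z)$. For $\bc\in\Gamma^j$ and $z\in\fh^j$, put
\[
\cF_\bc(z,y,u)=\Phi[\Theta_{c_1}(z_1),\dots,\Theta_{c_j}(z_j)],\qquad
\epsilon_i(\bc)=\sum_{l\leq j}x_{il}\,\ell(c_l).
\]
For $\bc'\in\Gamma^j$ and $\varpi\in\Pi^j$ we have
\begin{equation}\label{eq:quasi}
\cF_{\bc+\bc'}(z,y,u)=\cF_\bc\bigl(z+\bc'^\circ,y,u+\epsilon(\bc')\bigr),\qquad
\cF_{\bc+\varpi}=J(z)^{2L}\cF_\bc .
\end{equation}
Here $J$ is the product of the proportionality factors between $\Theta_{c_l+\varpi_l}$ and $\Theta_{c_l}$. By \eqref{eq:growth}, it is entire and has no zero, and $|J|\leq e^{O(Q^2)}$ when $\bc$, $\varpi$ and $z$ are $O(Q)$.

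Give entire functions the supremum norm on the ball $\|z\|\leq R$, and write $\|\cdot\|_{R,\rho}$ for the resulting norm $\|\cdot\|_\rho$. In this subsection we set
\[
\cM_j(R,\rho)=\max_{\bc\in\cC^j}\|\cF_\bc\|_{R,\rho}.
\]
By \eqref{eq:growth} and Lemma~\ref{lem:subst}(i), the inequalities \eqref{eq:chain} hold for normalized $\Phi$ whenever $R=O(Q)$.

\begin{lemma}\label{lem:gain}
Let $0\leq j\leq n$ and $-\Lambda\leq\rho'\leq\rho\leq\Lambda$. Let $\Gamma_1\subset\Gamma^j$ be a subgroup of rank $r$, independent of $m$, on which
$|\epsilon_i(\bc)|=O(\|\bc\|e^{\rho'w_i})$ for all $i$.
There are a constant $C\geq1$ and a system of at most $M/m$ linear conditions on $\Phi$ under which
\[
\cM_j(R,\rho')\leq\exp\Bigl(-(\rho-\rho')\,\vartheta\bigl(aj-\tfrac r2\bigr)H+O(T)\Bigr)\cM_j(CR,\rho)
\]
whenever $Q\leq R=O(Q)$.
\end{lemma}

\begin{proof}
Note that $r\leq aj$, and put $\vartheta=\vartheta(aj-r/2)$. Let $r_1$ be the rank of $\Gamma_1\cap\Pi^j$.

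\medskip

\noindent\textbf{Step 1: nearby leaves.} The group $\Gamma^j/(\Gamma_1+\Pi^j)$ has rank $sj-(r-r_1)$. So $\cC^j$ meets $O(Q^{sj-r+r_1})$ classes modulo $\Gamma_1+\Pi^j$. Choose in $\cC^j$ one representative $\bc$ of each. Any other element of $\cC^j$ in the same class is $\bc+\bc'+\varpi$, with $\bc'\in\Gamma_1$ and $\varpi\in\Pi^j$ of norm $O(Q)$. By \eqref{eq:quasi} and Lemma~\ref{lem:subst}(ii),
\[
\|\cF_{\bc+\bc'+\varpi}\|_{R,\rho'}\leq e^{O(T)}\|\cF_\bc\|_{R+O(Q),\rho'} .
\]
It is therefore enough to treat the representatives.

\medskip

\noindent\textbf{Step 2: tilting a leaf.} Since $\Pi^j$ embeds discretely in $\fh^j$, there are $\varpi_1,\dots,\varpi_p\in\Gamma_1\cap\Pi^j$, with $p\geq r_1/2$, such that the $\varpi_k^\circ$ are independent over $\C$. Complete them to a basis of $\fh^j$, with coordinates $\tau_1,\dots,\tau_{gj}$. For a representative $\bc$, put
\[
\cG(z,y,u)=\cF_\bc\Bigl(z,y,u+\sum_{k\leq p}\tau_k(z)\epsilon(\varpi_k)\Bigr)=\sum_{\ba,\nu}\cG_{\ba,\nu}(z)y^\ba u^\nu .
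\]
By Lemma~\ref{lem:subst}(ii), for radii $O(Q)$ the norms of $\cG$ and $\cF_\bc$ agree up to a factor $e^{O(T)}$, both at $\rho'$ and at $\rho$. By \eqref{eq:quasi}, translating $z$ by $\varpi_k^\circ$ multiplies $\cG$ by a nowhere vanishing entire function of $z$ alone. The same then holds for each $\cG_{\ba,\nu}$.

Let $H'=\lceil2\Lambda H\rceil$. Whenever $\bw\cdot\nu<\vartheta H$, require that
\[
\partial_\tau^{\mathbf e}\cG_{\ba,\nu}(0)=0\quad\text{for all $\mathbf e$ with }\
e_k<\lceil H'/Q\rceil\ \ (k\leq p),\quad e_k<H'\ \ (k>p).
\]
Over all representatives, this is $O(Q^{sj-r+r_1-p}H^{gj})=O(Q^{sj-r/2}H^{gj})$ conditions for each monomial. By Lemma~\ref{lem:count} there are at most $M/m$ in all.

By quasi-periodicity, the same derivatives vanish at all points $\sum_{k\leq p}q_k\varpi_k^\circ$ with integers $0\leq q_k<Q$. So Lemma~\ref{lem:schwarz} applies to these $\cG_{\ba,\nu}$. It saves a factor $O(e^{-2\Lambda H})$ when the radius is divided by a suitable constant. For the other monomials, passing from $\rho$ to $\rho'$ saves a factor $e^{-(\rho-\rho')\vartheta H}$. The lemma follows.
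\end{proof}

\begin{proposition}\label{prop:v0}
With $r=\dim_\Q\cR$, we have
\[
\frac1M\log|\Delta|_{v_0}\leq\kappa T\Bigl(a\sum_{l=1}^n\rho_{v_0,l}-\frac r2(\rho_+-\rho_-)\Bigr)+O(T\log m).
\]
\end{proposition}

\begin{proof}
We first bound the rows in terms of $\cM_n$. Let $R_0>0$ be small and fixed. For $c\in\cC$ and $\|t\|\leq R_0$, the vector $(A_{c,k}(t))_{k\leq d}$ is a multiple $\chi_c(t)$ of $(\Theta_{c,k}(z(t)))_{k\leq d}$. By \eqref{eq:growth}, $|\chi_c(t)|\leq e^{O(Q^2)}$. By \eqref{eq:zeta},
\[
F_\bc(t,u)=\prod_l\chi_{c_l}(t_l)^{2L}\cdot
\cF_\bc\Bigl(\bigl(z(t_l)\bigr)_l,\ \Bigl(u_i+\sum_lx_{il}(\zeta_i-\zeta)(t_l)\Bigr)_i\Bigr).
\]
For $\|t\|\leq R_0e^{-2\Lambda m}$ we have $|\zeta_i-\zeta|=O(e^{-2\Lambda w_i})$. So the shift of $u_i$ is $O(e^{-\Lambda w_i})$. Apply Cauchy's inequalities with this radius in $t$ and with radii $e^{-\Lambda w_i}$ in $u$. Since the rows have $|\bk|<H/m^2$ and $\bw\cdot\nu<\theta H$, each of them is bounded by
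\begin{equation}\label{eq:row0}
e^{\Lambda\theta H+O(T)}\cM_n(Q,-\Lambda).
\end{equation}
With \eqref{eq:chain}, this gives the bound $e^{O(H)}$ on all normalized $\Phi$.

Now cut the intervals $[\rho_{j+1},\rho_j]$ at $\rho_-$ and $\rho_+$. This gives at most $n+3$ intervals $[\rho',\rho]$ of positive length. To those not contained in $[\rho_-,\rho_+]$, apply Lemma~\ref{lem:gain} with $\Gamma_1=0$.

Let $[\rho',\rho]\subset[\rho_-,\rho_+]\cap[\rho_{j+1},\rho_j]$. Identify $\Gamma$ with a lattice in $\cV$ by means of $\ell$, and let $\Gamma_1$ be the projection of $\cR\cap\Gamma^n$ to the first $j$ factors. As $\rho_{j+1}<\rho_+$, hypothesis (b) shows that the projection is injective. So $\Gamma_1$ has rank $r$. If $\bc$ is the projection of $\lambda$, then by (a)
\[
\epsilon_i(\bc)=\sum_{l\leq n}\lambda_lx_{il}-\sum_{l>j}\lambda_lx_{il}=O\bigl(\|\bc\|e^{\rho'w_i}\bigr).
\]
The uniformity in $\bc$ comes from writing $\lambda$ in a basis. Thus Lemma~\ref{lem:gain} applies with rank $r$.

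All these conditions define a subspace of codimension at most $(n+3)M/m$. On it, we combine the resulting inequalities with \eqref{eq:chain} and \eqref{eq:row0}. The radii that occur are $O(Q)$. We obtain the left side of \eqref{eq:tel} up to $O(T)$, except that $\vartheta(aj)$ is replaced by $\vartheta(aj-r/2)$ on intervals of total length $\rho_+-\rho_-$. By \eqref{eq:vartheta}, this saves
$\frac r2\kappa T(\rho_+-\rho_-)+O(T\log m)$.
Lemma~\ref{lem:det} gives the result.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:units}}]
Apply the product formula to $\Delta\neq0$. Lemma~\ref{lem:out} and Propositions~\ref{prop:S} and~\ref{prop:v0} give, after division by $MT\kappa$,
\[
0\leq a\sum_{l=1}^n\sum_{v\in S}n_v\rho_{v,l}-\frac{n_{v_0}}2(\rho_+-\rho_-)\dim_\Q\cR+O\Bigl(\frac{\log m}{\sqrt m}\Bigr).
\]
Let $m$ tend to infinity. The theorem follows with $C_0=2a/n_{v_0}$, which depends only on $K$ and $\cV$.
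\end{proof}

\section{Expansions of Mahler values}\label{sec:mahler}

Only one property of Mahler values is used in the proof of Theorem~\ref{thm:main}. We isolate it here.

\begin{definition}\label{def:exp}
A complex number $\mu$ \textsl{has unit expansions} if there are a number field $K$, a finitely generated subgroup $\mathcal U\subset K^\times$, series $f_1,\dots,f_q\in K[[z_1,\dots,z_k]]$ converging near $0$ in $\C^k$, and a constant $C$, such that for every large integer $N$ we can write
\[
\mu=\sum_{\nu=1}^qa_\nu f_\nu(\beta_1,\dots,\beta_k)
\]
with $a_\nu\in K$ and $\beta_j\in\mathcal U$ satisfying $h(a_\nu)\leq CN$, $h(\beta_j)\leq CN$ and $|\beta_j|\leq e^{-N}$.
\end{definition}

\begin{lemma}\label{lem:mahler}
The numbers with unit expansions form a ring which contains all Mahler values. Finitely many such numbers can be expanded with the same $f_\nu$ and the same $\beta_j$.
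\end{lemma}

\begin{proof}
The assertions on sums, products and common expansions follow by using disjoint sets of variables. Algebraic numbers clearly have unit expansions.

Let $f$ be a Mahler function. It is a component of a vector $\mathbf f$ of convergent series over a number field $K$ which satisfies $\mathbf f(z)=A(z)\mathbf f(z^q)$, with $A$ a matrix over $K(z)$; see \cite{Be,Ni}. Let $\alpha$ be algebraic, with $0<|\alpha|<1$, and not a pole of $f$. We may assume that $\alpha\in K$. Choose $k_0$ such that the modulus of $\alpha'=\alpha^{q^{k_0}}$ is smaller than the radius of convergence of $\mathbf f$ and than the modulus of every non-zero pole of $A$.

The function $f(z)$ is a $K(z)$-linear combination of the components of $\mathbf f(z^{q^{k_0}})$. Take the constant term of the Laurent expansion at $\alpha$. This shows that $f(\alpha)$ is a $K$-linear combination of the components of $\widetilde{\mathbf f}(\alpha')$, where $\widetilde{\mathbf f}$ consists of the derivatives of $\mathbf f$ up to some order. Differentiating the system gives $\widetilde{\mathbf f}(z)=\widetilde A(z)\widetilde{\mathbf f}(z^q)$, where $\widetilde A$ has no new poles. Hence
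\[
\widetilde{\mathbf f}(\alpha')=\widetilde A(\alpha')\widetilde A(\alpha'^{\,q})\cdots\widetilde A(\alpha'^{\,q^{k-1}})\,\widetilde{\mathbf f}(\alpha'^{\,q^k}).
\]
The entries of the matrix product have height $O(q^k)$. Given $N$, take the least $k$ with $|\alpha'|^{q^k}\leq e^{-N}$. Then $q^k=O(N)$, as required.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

A linear relation over $\bM$ can be cleared of denominators. By Lemma~\ref{lem:mahler}, Theorem~\ref{thm:main} is therefore a special case of the next statement.

\begin{theorem}\label{thm:strong}
Let $\lambda_1,\dots,\lambda_p\in\bP$ be linearly independent over $\Qb$, and let $\mu_1,\dots,\mu_p$ have unit expansions. If $\sum\mu_i\lambda_i=0$, then all the $\mu_i$ vanish.
\end{theorem}

\begin{proof}
Suppose that $\sum\mu_i\lambda_i=0$ and $\mu_1\neq0$. Take common expansions of the $\mu_i$ and clear denominators. For large $N$ we get
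\[
D(N)\mu_i=\sum_{\nu=1}^qb_{i\nu}(N)f_\nu(\beta(N)).
\]
Here $D(N)$ is a positive integer, and the $b_{i\nu}(N)\in K$ are algebraic integers whose conjugates are at most $e^{C_1N}$. Let $S$ be a finite set of places, containing the archimedean ones, with $\mathcal U\subset\cO_S^\times$. Put $\cV=\sum K\lambda_i$. The positive constants $C_1,C_2,\dots$ will not depend on the integer $L\geq1$ introduced below.

By a diagonal argument, restrict $N$ to an infinite set with two properties. First, the limits
\[
\varepsilon_{v,j}=\lim N^{-1}\log|\beta_j(N)|_v\qquad(v\in S,\ 1\leq j\leq k)
\]
exist. The product formula gives $\sum_{v\in S}n_v\varepsilon_{v,j}=0$. Second, each polynomial over $K$ in the $b_{i\nu}(N)$ and the $\beta_j(N)$ vanishes either for all large $N$ or for only finitely many $N$. We identify sequences that agree for large $N$.

Let $E_L$ be the $K$-span of the sequences $\beta^\bk$ with $|\bk|\leq L$. For $\varphi\in E_L\setminus\{0\}$ we have $\varphi(N)=O(1)$, and Liouville's inequality gives
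\begin{equation}\label{eq:liou}
|\varphi(N)|\geq e^{-C_2LN}\quad\text{for large }N .
\end{equation}
Fix an integer $C_3\geq C_1+C_2+2$ and set
\[
\rho_-=-(C_2+2)L,\qquad\rho_+=-(C_2+1)L .
\]
Let $\psi_i$ be the sequence obtained from $\sum_\nu b_{i\nu}f_\nu(\beta)$ by keeping only the terms of degree less than $C_3L$ in each $f_\nu$. Then
\begin{equation}\label{eq:trunc}
\psi_i(N)=D(N)\mu_i+O(e^{\rho_-N}).
\end{equation}
In particular $|\psi_1(N)|\geq|\mu_1|/2$ for large $N$.

\medskip

\noindent\textbf{The variables.} Put $C_4=C_3+1$. Choose a $K$-basis $x_1,\dots,x_n$ of $\sum_{i,\nu}b_{i\nu}E_{C_4L}$ made of sequences of the form $b_{i\nu}\beta^\bk$. Then $1\leq n\leq pq\dim_KE_{C_4L}$, and each hyperplane contains $x(N)\in\cO_S^n$ for only finitely many $N$. For $x_l=b_{i\nu}\beta^\bk$, put
\[
\rho_{v,l}=C_1+1+\sum_jk_j\varepsilon_{v,j}.
\]
For large $N$ we have $|x_l(N)|_v\leq e^{\rho_{v,l}N}$ at all $v\in S$. Moreover
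\begin{equation}\label{eq:def}
\sum_{l=1}^n\sum_{v\in S}n_v\rho_{v,l}\leq n(C_1+1)\,\#S .
\end{equation}

\medskip

\noindent\textbf{The linear forms.} For $\varphi\in E_L$, write $\varphi\psi_i=\sum_lc_{il}x_l$ with $c_{il}\in K$. Define $\lambda(\varphi)\in\cV^n$ by $\lambda(\varphi)_l=\sum_ic_{il}\lambda_i$, and let $\cR$ be the image of this linear map. By \eqref{eq:trunc} and the assumed relation,
\[
\sum_l\lambda(\varphi)_l\,x_l(N)=\varphi(N)\sum_i\lambda_i\psi_i(N)=O(e^{\rho_-N}).
\]
This is hypothesis (a) of Theorem~\ref{thm:units}.

Suppose that $\lambda(\varphi)_l=0$ for all $l$ with $\rho_{v_0,l}\geq\rho_+$. Since the $\lambda_i$ are independent over $K$, we get $c_{1l}=0$ for these $l$. Hence $\varphi\psi_1=O(e^{\rho_+N})$, and \eqref{eq:liou} forces $\varphi=0$. This proves hypothesis (b). It also shows that $\varphi\mapsto\lambda(\varphi)$ is injective, so that $\dim_\Q\cR\geq\dim_KE_L$.

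\medskip

\noindent\textbf{Conclusion.} Theorem~\ref{thm:units} and \eqref{eq:def} yield
\[
L\dim_KE_L\leq C_5\dim_KE_{C_4L}\qquad\text{for all }L\geq1 .
\]
Fix $L\geq C_5C_4^{k+1}$. By iteration, $\dim_KE_{C_4^jL}\geq C_4^{(k+1)j}$ for all $j$. But this dimension is at most $(C_4^jL+1)^k$, which is a contradiction for large $j$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:AST}}]
The coordinates of $u$ in a basis over $\Qb$ are $1$-periods. For a field $F$ between $\Qb$ and $\C$, the smallest subspace defined over $F$ and containing $u$ has dimension equal to the rank of these coordinates over $F$. By Theorem~\ref{thm:main}, the ranks over $\Qb$ and over $\bM$ are equal. The two subspaces are nested, so they coincide. Now apply Theorem~\ref{thm:W}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:quot}}]
The first assertion is the case $p=2$ of Theorem~\ref{thm:main}. The numbers in (i) and (ii) are $1$-periods, and they are transcendental by Schneider's theorems \cite{Sch1,Sch2}. Since $1\in\bP$, they do not lie in $\bM$. For (iii), Euler's formula
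\[
{}_2F_1(a,b;c;z)=\frac1{B(b,c-b)}\int_0^1t^{b-1}(1-t)^{c-b-1}(1-zt)^{-a}\,dt
\]
expresses the value as a quotient of two $1$-periods.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:Sch}}]
If $\wp(\mu)$ is algebraic or infinite, then $\mu$ is a $1$-period. By Theorem~\ref{thm:quot} it is algebraic. This contradicts Schneider's theorem that a non-zero elliptic logarithm of an algebraic point is transcendental \cite{Sch1}.

If $j(\tau)$ is algebraic, then $\tau$ is a quotient of two periods of an elliptic curve over $\Qb$. So $\tau$ is algebraic by Theorem~\ref{thm:quot}, and Schneider's theorem on the modular function \cite{Sch1} shows that it is quadratic.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} B.~Adamczewski and Y.~Bugeaud, {\it On the complexity of algebraic numbers I. Expansions in integer bases}, Ann. of Math. \textbf{165} (2007), 547--565.

\bibitem{AF1} B.~Adamczewski and C.~Faverjon, {\it M\'ethode de Mahler: relations lin\'eaires, transcendance et applications aux nombres automatiques}, Proc. London Math. Soc. \textbf{115} (2017), 55--90.

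\bibitem{AF2} B.~Adamczewski and C.~Faverjon, {\it A Liouville-type inequality for values of Mahler M-functions}, arXiv:2604.08208.

\bibitem{AF3} B.~Adamczewski and C.~Faverjon, {\it Linear disjointness and values of Mahler M-functions}, arXiv:2611.12396.

\bibitem{Ba} A.~Baker, {\it Transcendental Number Theory}, Cambridge University Press, 1975.

\bibitem{Be} P.-G.~Becker, {\it $k$-regular power series and Mahler-type functional equations}, J. Number Theory \textbf{49} (1994), 269--286.

\bibitem{Bu} Y.~Bugeaud, {\it On the rational approximation to the Thue--Morse--Mahler numbers}, Ann. Inst. Fourier \textbf{61} (2011), 2065--2076.

\bibitem{Ch} G.~V.~Chudnovsky, {\it Irrationality exponents of logarithmic numbers: values, quotients, and graded approximation}, arXiv:2610.28079.

\bibitem{CZ} P.~Corvaja and U.~Zannier, {\it Some new applications of the subspace theorem}, Compositio Math. \textbf{131} (2002), 319--340.

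\bibitem{EV} H.~Esnault and E.~Viehweg, {\it Dyson's lemma for polynomials in several variables (and the theorem of Roth)}, Invent. Math. \textbf{78} (1984), 445--490.

\bibitem{Ev} J.-H.~Evertse, {\it On sums of $S$-units and linear recurrences}, Compositio Math. \textbf{53} (1984), 225--244.

\bibitem{Fa} G.~Faltings, {\it Diophantine approximation on abelian varieties}, Ann. of Math. \textbf{133} (1991), 549--576.

\bibitem{Fu} W.~Fulton, {\it Intersection Theory}, second edition, Springer, 1998.

\bibitem{HW} A.~Huber and G.~W\"ustholz, {\it Transcendence and Linear Relations of $1$-Periods}, Cambridge Tracts in Math. \textbf{227}, Cambridge University Press, 2022.

\bibitem{La} M.~Laurent, {\it Linear forms in two logarithms and interpolation determinants}, Acta Arith. \textbf{66} (1994), 181--199.

\bibitem{Laz} R.~Lazarsfeld, {\it Positivity in Algebraic Geometry I}, Springer, 2004.

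\bibitem{LJZ} J.~Liu, K.~Jiang and P.~Zhang, {\it Irrationality exponents of logarithms of positive rational numbers}, arXiv:2610.10192.

\bibitem{Ma} K.~Mahler, {\it Arithmetische Eigenschaften der L\"osungen einer Klasse von Funktionalgleichungen}, Math. Ann. \textbf{101} (1929), 342--366.

\bibitem{Ni} Ku.~Nishioka, {\it Mahler Functions and Transcendence}, Lecture Notes in Math. \textbf{1631}, Springer, 1996.

\bibitem{OA} OpenAI, {\it The irrationality exponent of $\pi$ is $2$}, preprint, September 24, 2026, \url{https://github.com/openai/math}.

\bibitem{Ph1} P.~Philippon, {\it Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs}, Bull. Soc. Math. France \textbf{114} (1986), 355--383.

\bibitem{Ph2} P.~Philippon, {\it Groupes de Galois et nombres automatiques}, J. London Math. Soc. \textbf{92} (2015), 596--614.

\bibitem{PW} P.~Philippon and M.~Waldschmidt, {\it Formes lin\'eaires de logarithmes sur les groupes alg\'ebriques commutatifs}, Illinois J. Math. \textbf{32} (1988), 281--314.

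\bibitem{Sch1} Th.~Schneider, {\it Einf\"uhrung in die transzendenten Zahlen}, Springer, 1957.

\bibitem{Sch2} Th.~Schneider, {\it Zur Theorie der Abelschen Funktionen und Integrale}, J. Reine Angew. Math. \textbf{183} (1941), 110--128.

\bibitem{Se} J.-P.~Serre, {\it Quelques propri\'et\'es des groupes alg\'ebriques commutatifs}, Appendix~II in M.~Waldschmidt, {\it Nombres transcendants et groupes alg\'ebriques}, Ast\'erisque \textbf{69--70} (1979).

\bibitem{Wu} G.~W\"ustholz, {\it Algebraische Punkte auf analytischen Untergruppen algebraischer Gruppen}, Ann. of Math. \textbf{129} (1989), 501--517.

\bibitem{R1} {\it The base-$b$ irrationality exponent of $\pi$ is one}, preprint, arXiv:2612.06532.

\bibitem{R2} {\it Ridout's theorem for $\pi$}, preprint, arXiv:2612.11441.

\end{thebibliography}

\end{document}
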